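# On adapted stratification and geometric discrepancy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the discrepancy of classes of convex sets by means of stratified designs whose directions are fitted to the class. For rectangles rotated by an angle in $[-\theta,\theta]$, with $0<\theta<\pi/4$, the least discrepancy of $N$ points was known to lie between $N^{1/5}$ and $N^{1/4}\sqrt{\log N}$. We prove that its exact order is $N^{1/5}$, and that the order is $N^{1/4}$ when all rotations are allowed. We then show that Beck's bound $N^{1/4}\sqrt{\log N}$ is not sharp for discs of bounded radius, whose discrepancy is $O((N\log N)^{1/4})$. The same estimate holds for the homothetic copies of any planar convex body, and an analogue holds for balls in every dimension. In the stratified designs used here, the mean error is controlled by the directions of the strata, whatever the position of their boundaries. The directions are chosen first, and the remaining freedom serves to reduce the fluctuations.

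## 1 Introduction

The simplest way to estimate a volume is to count sample points. When the same $N$ points must serve a whole class of sets, the largest counting error is called the discrepancy. Its least possible value is the central object of the theory of irregularities of distribution (Beck and Chen 1987; Matoušek 1999).

In the plane, this value is of order $\log N$ for axis-parallel rectangles. For arbitrarily rotated rectangles and for discs, Beck (1987) proved a lower bound of order $N^{1/4}$; see also Montgomery (1994). He obtained the upper bound $N^{1/4}\sqrt{\log N}$ by drawing one uniform point in each cell of a square grid. Matoušek (1995) removed the logarithm for half-planes. To our knowledge, it has not been reduced for discs.

Bilyk et al. (2011) studied the transition between these two regimes by restricting the set of rotations. For an interval of rotations $[-\theta,\theta]$ with $0<\theta<\pi/4$, Bilyk and Mastrianni (2023) proved a lower bound of order $N^{1/5}$, which left a polynomial gap with Beck's upper bound. Anisotropic grids attain the order $N^{1/5}$ *in quadratic mean* for such classes (Brandolini and Travaglini 2022; Beretti 2024). These results do not control the supremum, and we know of no earlier uniform bound with an exponent below $1/4$.

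In fitting the directions of the strata we follow Étoré et al. (2011), who study Monte Carlo integration with hyperrectangular strata. They show that the limiting variance depends on the directions of the strata and not on the abscissae of their boundaries, and they conclude that the directions should be fitted to the integrand. A similar pattern holds here for a class of indicator functions. The directions are fitted to the class and control the mean error. The positions of the points are then free, and we use them to reduce what remains.

This closes the gap for an interval of rotations, with no logarithmic loss (Theorem 1). It also lowers the power of the logarithm in Beck's bound, for discs of bounded radius, homothetic convex bodies and balls (Theorems 2 and 3). We do not determine the exact order in these last cases.

Section 2 introduces two stratified designs, and Section 3 analyses their error as a function of the directions. Section 4 explains how the directions and the boundaries are selected. Section 5 contains the discrepancy bounds. All proofs are gathered in Section 6.

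## 2 An introduction to stratified designs

We write $\lambda$ for the Lebesgue measure, $B_\varepsilon$ for the closed centred ball of radius $\varepsilon$, and $U=[0,1)^d$. The Fourier transform is $\hat f(\xi)=\int f(x)e^{-2\pi i\langle\xi,x\rangle}dx$. The letter $c$ denotes constants that do not depend on $N$ and may change from line to line.

For a locally finite family of points $X$ and a bounded measurable set $C$, put
$$\Delta_N(X,C)=\#(X\cap C)-N\lambda(C).$$
The discrepancy of a class $\mathcal A$ and its periodic version are
$$D(N,\mathcal A)=\inf_P\sup_{A\in\mathcal A}|\Delta_N(P,A\cap U)|,\qquad D^{\rm per}(N,\mathcal A)=\inf_P\sup_{A\in\mathcal A}|\Delta_N(P+\mathbb Z^d,A)|,$$
where $P$ runs over the families of $N$ points of $U$. For a translation invariant class of planar sets of diameter at most one, $D^{\rm per}\le4D$. Lower bounds proved on the torus therefore apply to $D$.

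Let $\mathcal A_U=\{A\cap U:A\in\mathcal A\}\cup\{U\}$. Adding or deleting $|\Delta_N(X,U)|$ points of $X\cap U$ shows that, for every $X$,
$$D(N,\mathcal A)\le2\sup_{C\in\mathcal A_U}|\Delta_N(X,C)|.\tag{1}$$

Both of our designs place one point in each stratum of a partition into hyperrectangles of volume $1/N$. The directions of the strata are the columns of an orthonormal matrix $\mu$.

The *slab design* is planar. Given $a\ge1$, $b=N/a$ and real offsets $(\alpha_j)_{j\in\mathbb Z}$, it is
$$X=\Big\{\frac ja\,\mu_1+\frac{i-\alpha_j}{b}\,\mu_2:\ i,j\in\mathbb Z\Big\}.\tag{2}$$
The plane is stratified along $\mu_1$ into slabs of width $1/a$, and $\alpha_j$ locates the boundaries of the strata within the $j$-th slab.

The *window design* is defined for every $d\ge2$. Let $\Lambda=z+N^{-1/d}\mu\mathbb Z^d$ be the set of centres of cubic strata. Fix a smooth radial probability density $\varphi$ supported in $B_{1/2}$. Given $K\ge1$, put $h=N^{-1/d}/K$ and
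$$X=\{X_x=x+hZ_x:\ x\in\Lambda\},\tag{3}$$
where the $Z_x$ are independent with density $\varphi$. Each point is thus drawn in a window $K$ times smaller than its stratum. When $N=n^d$ and $\mu=\mathrm{Id}$, there is also a *periodic* version, in which one independent variable $Z_x$ is used for each class of $x$ modulo $\mathbb Z^d$.

## 3 Asymptotic analysis of the designs

We start with the slab design, in the coordinates $x=\langle\mu_1,\cdot\rangle$ and $y=\langle\mu_2,\cdot\rangle$. Let $\mathcal L(\mu,\kappa)$ consist of the empty set and of the sets
$$C=\{x_-\le x\le x_+,\ g(x)\le y\le f(x)\},$$
where $f\ge g$, $f$ is concave, $g$ is convex, both are $\kappa$-Lipschitz, and $f=g$ at $x_\pm$. These are the convex sets whose boundary is nowhere nearly parallel to $\mu_2$. The class is stable under translations, positive dilations and finite intersections.

Let $J$ be the interval of integers $j$ for which the line $\{x=j/a\}$ meets $[-1,2]^2$, so that $\#J\le6a$. Let $\psi(t)=t-\lfloor t\rfloor-1/2$, and define
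$$W(\alpha)=\sup_{\beta,\tau\in\mathbb R}\ \max_{I}\Big|\sum_{j\in I}\psi(\beta j+\tau+\alpha_j)\Big|,$$
where $I$ runs over the subintervals of $J$.

**Proposition 1.** *Let $X$ be given by (2), and let $C\in\mathcal L(\mu,\kappa)$ be contained in $[-1,2]^2$. Then*
$$\Delta_N(X,C)=R+\sum_{j:\,x_-\le j/a\le x_+}\Big[\psi\big((bg(j/a)+\alpha_j)^-\big)-\psi\big(bf(j/a)+\alpha_j\big)\Big],\tag{4}$$
*where $\psi(t^-)$ is the left limit, $R$ does not depend on the offsets, and $|R|\le\kappa N/a^2$. If $f$ and $g$ are piecewise affine with $q$ pieces in all, then*
$$|\Delta_N(X,C)|\le\kappa N/a^2+qW(\alpha).\tag{5}$$

The first term in (5) reflects the choice of the direction. The second reflects the choice of the boundaries, and it involves neither $\mu$ nor $\kappa$.

The analysis of the window design for a class $\mathcal C$ uses an auxiliary class $\mathcal K$ of compact sets and two assumptions.

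**A1** There is an integrable function $M:S^{d-1}\to[0,\infty]$ such that $|\hat 1_C(\rho u)|\le M(u)\rho^{-(d+1)/2}$ for all $C\in\mathcal K$, $\rho>0$ and $u\in S^{d-1}$.

**A2** There are constants $c_1,q_1$ such that, for each $\varepsilon\in(0,1]$, one can find at most $(c_1/\varepsilon)^{q_1}$ pairs $C^-\subset C^+$ in $\mathcal K$ with $\lambda(C^+\setminus C^-)\le c_1\varepsilon$ and with the following property. Every $C\in\mathcal C$ satisfies $C^-+B_\varepsilon\subset C$ and $C+B_\varepsilon\subset C^+$ for one of these pairs.

Define the criterion
$$V_K(\mu)=\sum_{j\in\mathbb Z^d\setminus\{0\}}M\Big(\frac{\mu j}{|j|}\Big)\,|j|^{-(d+1)/2}\,|\hat\varphi(j/K)|.$$

**Proposition 2.** *Assume A1–A2. Let $N\ge2$, $1\le K\le N^{1-1/d}$ and $\Gamma=N^{1/2-1/(2d)}V_K(\mu)$. With probability at least $1/2$, the design (3) satisfies*
$$\sup_{C\in\mathcal C}|\Delta_N(X,C)|\le c\Big[1+\Gamma+\sqrt{(N^{1-1/d}/K+\Gamma)\log N}\Big],$$
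*where $c$ depends only on $c_1$ and $q_1$. The same holds for the periodic version, provided that the sets $C^+$ associated with $\varepsilon=h$ have diameter less than one.*

Here again the bound depends on $\mu$ and not on the position $z$ of the boundaries. In particular, for $N\ge3$ and $K=(\log N)^{1/d}$,
$$V_K(\mu)\le cK^{(d-1)/2}\quad\Longrightarrow\quad\sup_{C\in\mathcal C}|\Delta_N(X,C)|\le c\,(N\log N)^{\frac12-\frac1{2d}}\tag{6}$$
with probability at least $1/2$.

*Remark 1.* Beck's design corresponds to a bounded $K$, and the lattice to $K=\infty$. Chen and Travaglini (2009) compare such designs in quadratic mean. The mean of (3) is the smoothed count used in classical lattice point estimates (Hlawka 1950). The gain in (6) comes from letting $K$ grow slowly with $N$.

## 4 An adapted choice of the strata

When the boundaries of the test sets avoid an arc of directions, we use the slab design and take $\mu_2$ in that arc. Otherwise we use the window design, with a matrix that makes $V_K$ small.

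For a planar convex body $C$, let $S_C$ be the image of the arc length on $\partial C$ under the outer normal map. For a finite measure $\nu$ on the circle, put
$$\nu^*(u)=\sup_{0<t\le\pi/2}t^{-1}\,\nu\{v:\ v\text{ is within angle }t\text{ of }u\text{ or of }-u\}.$$

**Proposition 3.** *(i) Under A1, for each $K\ge1$ there is a rotation $\mu$ such that $V_K(\mu)\le c\|M\|_1K^{(d-1)/2}$.*

*(ii) The class of planar convex bodies $C$ with $S_C\le\nu$ satisfies A1 with $M=\sqrt{\nu^*}$.*

Part (ii) is a version of the maximal estimate of Brandolini et al. (2001).

It remains to choose the offsets of the slab design. Call a *wedge* the intersection of a half-plane with a set $\{x\le t\}$ or $\{x<t\}$. Half-planes may be open or closed.

**Proposition 4.** *There is an absolute constant $c_0$ with the following property. For any planar points $p_j^l$, where $1\le j\le n$ and $1\le l\le L$, there are signs $\epsilon_1,\dots,\epsilon_n$ such that*
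$$\Big|\sum_{j:\,p_j^l\in T}\epsilon_j\Big|\le c_0(Ln)^{1/4}\qquad\text{for every }l\text{ and every wedge }T.$$

The proof extends the chaining argument of Matoušek (1995), which treats half-planes with $L=1$. It relies on the partial colouring method of Beck and of Spencer (1985).

We apply Proposition 4 with $L=n=\#J$. After a shift of the indices, which does not change $W$, we may assume that $J=\{1,\dots,n\}$. The offsets are computed by the following procedure, in which $\{\cdot\}$ denotes the fractional part.

1. **Initialization.** Set $\alpha_j=0$ for all $j$.
2. **Iteration.** Repeat the following steps $\lceil\log_2n\rceil$ times.
   - (a) Form the points $p_j^l=(j,\{lj/n+\alpha_j/2\})$ for $1\le j\le n$ and $0\le l<n$.
   - (b) Choose signs $\epsilon_j$ according to Proposition 4.
   - (c) Replace $\alpha_j$ by $\alpha_j/2+(1-\epsilon_j)/4$.

**Corollary 1.** *The resulting offsets satisfy $W(\alpha)\le12c_0\sqrt n+1/2$.*

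## 5 Applications in geometric discrepancy

### 5.1 Rotated rectangles and polygons

Let $\Omega$ be a set of directions of lines. Denote by $\mathcal P_q(\Omega)$ the class of compact convex polygons with at most $q$ sides, all having their directions in $\Omega$.

**Theorem 1.** *(i) If $\Omega$ is not dense, then $D(N,\mathcal P_q(\Omega))\le c_\Omega\,q\,N^{1/5}$.*

*(ii) For every $\Omega$, $D(N,\mathcal P_q(\Omega))\le c\,q\,N^{1/4}$.*

Let $\mathcal R_\theta$ be the class of rectangles obtained by rotating an axis-parallel rectangle through an angle in $[-\theta,\theta]$. For $0<\theta<\pi/4$ and large $N$, Bilyk and Mastrianni (2023) prove that $D(N,\mathcal R_\theta)\ge c_\theta N^{1/5}$ with $c_\theta>0$. Beck (1987) proves that $D(N,\mathcal R_{\pi/4})\ge cN^{1/4}$ with $c>0$. Theorem 1 matches both bounds.

**Corollary 2.** *As $N\to\infty$,*
$$D(N,\mathcal R_\theta)\asymp N^{1/5}\quad(0<\theta<\pi/4),\qquad D(N,\mathcal R_{\pi/4})\asymp N^{1/4}.$$

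*Remark 2.* The design behind Theorem 1(i) has $a=N^{2/5}$ and $b=N^{3/5}$. These are the proportions of the grids used by Brandolini and Travaglini (2022) for quadratic averages. With equal offsets, a side parallel to $\mu_1$ can produce an error of order $N^{2/5}$, so the choice of the offsets is essential for a uniform bound.

### 5.2 Discs and homothetic copies of a convex body

For a planar convex body $A$, let $\mathcal H(A)=\{v+sA:\ v\in\mathbb R^2,\ 0\le s\le1\}$.

**Theorem 2.** *Let $N\ge2$.*

*(i) For every planar convex body $A$, $D(N,\mathcal H(A))\le c_A(N\log N)^{1/4}$.*

*(ii) If the directions of the tangents at the regular points of $\partial A$ are not dense, then $D(N,\mathcal H(A))\le c_AN^{1/5}(\log N)^{2/5}$.*

Part (i) applies to all discs whose radius is at most a given constant. Part (ii) applies, for instance, to the lens formed by two overlapping discs of equal radius and distinct centres.

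Brandolini and Travaglini (2022) prove lower bounds of order $N^{1/4}$ when $\partial A$ is $C^2$, and of order $N^{1/5}$ when $\partial A$ is piecewise $C^2$ and $A$ is not a polygon. The powers of $N$ in Theorem 2 are therefore optimal for these bodies.

### 5.3 Balls in higher dimension

**Theorem 3.** *Let $A\subset\mathbb R^d$, $d\ge2$, be a convex body of diameter less than one, whose boundary is $C^\infty$ with positive Gaussian curvature. Let*
$$\mathcal S(A)=\{v+sOA:\ v\in\mathbb R^d,\ 0\le s\le1,\ O\in SO(d)\}.$$
*Then, for $N\ge2$,*
$$D^{\rm per}(N,\mathcal S(A))\le c_A(N\log N)^{\frac12-\frac1{2d}}.$$

Beck (1987) places this quantity between constant multiples of $N^{1/2-1/(2d)}$ and $N^{1/2-1/(2d)}\sqrt{\log N}$. His upper bound is thus not sharp for these bodies, in any dimension.

*Remark 3.* For discs, a gap of $(\log N)^{1/4}$ remains. The order $(N\log N)^{1/4}$ also appears in the lower bound of Hardy (1916) for the circle problem, but we have no such bound for arbitrary point sets. Our method does not cover discs of unbounded radius or spherical caps.

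## 6 Proofs

### 6.1 Proofs of Section 3

*Proof of Proposition 1.* Let $\ell=f-g$ on $[x_-,x_+]$ and $\ell=0$ elsewhere. An interval $[t_1,t_2]$ contains exactly $t_2-t_1-\psi(t_2)+\psi(t_1^-)$ integers. Applying this on each line $\{x=j/a\}$ gives (4) with
$$R=N\Big(\frac1a\sum_j\ell(j/a)-\int\ell\Big).$$

The function $\ell$ is continuous on $\mathbb R$, $2\kappa$-Lipschitz, and concave on $[x_-,x_+]$. Hence $\ell'$ has total variation at most $8\kappa$. On the interval of length $1/a$ centred at $t$, two integrations by parts give
$$\int\ell-\frac{\ell(t)}a=\int\frac12\Big(\frac1{2a}-|s-t|\Big)^2d\ell'(s).$$
The kernel is at most $1/(8a^2)$. Summing over the intervals gives $|R|\le\kappa N/a^2$.

On an affine piece of $f$ or $g$, the arguments of $\psi$ in (4) have the form $\beta j+\tau+\alpha_j$, and $j$ ranges over an interval. The corresponding sum is at most $W(\alpha)$ in absolute value. This remains true for left limits, since $\tau$ is arbitrary in the definition of $W$. This proves (5). ∎

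*Proof of Proposition 2.* Put $p_C(x)=\mathbb P(x+hZ\in C)$, where $Z$ has density $\varphi$. This function is smooth and compactly supported, and its Fourier transform is $\hat1_C(\xi)\hat\varphi(h\xi)$. The dual lattice is $N^{1/d}\mu\mathbb Z^d$. The Poisson summation formula and A1 therefore give
$$\Big|\sum_{x\in\Lambda}p_C(x)-N\lambda(C)\Big|\le N\sum_{j\ne0}|\hat1_C(N^{1/d}\mu j)|\,|\hat\varphi(j/K)|\le\Gamma,\qquad C\in\mathcal K.\tag{7}$$
We may assume that $\Gamma<\infty$.

We use A2 at two scales. Call *coarse* the pairs $(G^-,G^+)$ obtained for $\varepsilon=h$, and *fine* the pairs $(F^-,F^+)$ obtained for $\varepsilon=1/N$.

For a coarse pair, let $E$ be the set of $x\in\Lambda$ whose window $x+B_{h/2}$ is contained in $G^+$ and disjoint from $G^-$. By (7),
$$\#E\le\sum_{x\in\Lambda}\big(p_{G^+}(x)-p_{G^-}(x)\big)\le c_1Nh+2\Gamma=:\sigma^2.$$
The points $X_x$, $x\in E$, are independent. This also holds in the periodic case, because $E\subset G^+$ then contains at most one point of each class modulo $\mathbb Z^d$.

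Since $h\ge1/N$, there are at most $2(c_1N)^{2q_1}$ choices of a set $E$ and of a member $F$ of a fine pair. By Hoeffding's inequality, with probability at least $1/2$, all of them satisfy
$$\Big|\sum_{x\in E}\big(1_F(X_x)-p_F(x)\big)\Big|\le t:=c\,\sigma\sqrt{\log N}.\tag{8}$$

Assume (8). Take $C\in\mathcal C$, together with its coarse pair and its fine pair. A window that meets $C$ lies in $G^+$, and a window that meets $G^-$ lies in $C$. So for $x\notin E$ the window is either contained in $C$ or disjoint from it, and $1_C(X_x)=p_C(x)$. It follows that
$$\Big|\#(X\cap C)-\sum_{x\in\Lambda}p_C(x)\Big|=\Big|\sum_{x\in E}\big(1_C(X_x)-p_C(x)\big)\Big|\le t+\sum_{x\in\Lambda}\big(p_{F^+}(x)-p_{F^-}(x)\big)\le t+c_1+2\Gamma.$$
Applying (7) to $F^-$ and $F^+$ also gives $|\sum_xp_C(x)-N\lambda(C)|\le\Gamma+c_1$. Adding the two bounds proves the proposition. ∎

### 6.2 Proofs of Section 4

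*Proof of Proposition 3.* (i) If $\mu$ follows the Haar measure on $SO(d)$, then each $\mu j/|j|$ is uniform on the sphere. Moreover $|\hat\varphi(\xi)|\le c(1+|\xi|)^{-d}$. The mean of $V_K(\mu)$ is thus at most
$$c\|M\|_1\sum_{j\ne0}|j|^{-(d+1)/2}(1+|j|/K)^{-d}\le c\|M\|_1K^{(d-1)/2}.\tag{9}$$

(ii) The Hardy–Littlewood inequality shows that $\{\nu^*>s\}$ has measure at most $c\,\nu(S^1)/s$. Hence $\sqrt{\nu^*}$ is integrable.

Fix $u$ with $\nu^*(u)<\infty$, and use $s=\langle u,\cdot\rangle$ as first coordinate. Write $C$ as the region between a convex function $g$ and a concave function $f$, and let $\ell$ be the chord length, extended by zero. Then
$$2\pi\rho\,|\hat1_C(\rho u)|=\Big|\int e^{-2\pi i\rho s}\,d\ell(s)\Big|.$$
The measure $d\ell$ is the sum of $(f'-g')\,ds$ and of two atoms. The atoms correspond to the sides of $C$ with normals $\pm u$, if there are any.

Let $0<t\le\pi/2$. Consider the atoms, the part of $f'ds$ where $|f'|\ge\cot t$, and the part of $g'ds$ where $|g'|\ge\cot t$. They come from boundary points whose normal is within angle $t$ of $\pm u$, so their total mass is at most $t\nu^*(u)$.

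The set $\{|f'|<\cot t\}$ is an interval on which $f'$ is monotone. An integration by parts bounds its contribution by $4\cot t/(2\pi\rho)\le1/(\rho t)$, and the same holds for $g$. Therefore
$$2\pi\rho\,|\hat1_C(\rho u)|\le t\nu^*(u)+\frac2{\rho t},$$
and the last term is absent when $t=\pi/2$. Choosing $t=\min\{\pi/2,(\rho\nu^*(u))^{-1/2}\}$ bounds the right-hand side by $3\sqrt{\nu^*(u)/\rho}$. ∎

The proof of Proposition 4 uses two known results. For $w\in\mathbb R^m$ and a set of indices $S$, write $w(S)=\sum_{j\in S}w_j$. A *constraint* is a pair $(v,s)$ with $v\in\mathbb R^m$ and $s\ge0$. Its *cost* is $e^{-s^2/16}$, and $w$ *satisfies* it if $|\langle w,v\rangle|\le s|v|$.

**Lemma 1** (Haussler 1995; Matoušek 1999, Lemma 5.14). *There is an absolute constant $c_2$ such that the following holds for any $m$ planar points and any $0<\delta\le m$. A family of index sets cut out by half-planes, whose pairwise symmetric differences have more than $\delta$ elements, has at most $c_2(m/\delta)^2$ members.*

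**Lemma 2** (Lovett and Meka 2015). *Let $\chi\in[-1,1]^m$, and consider finitely many constraints of total cost at most $m/16$. There is $\chi'\in[-1,1]^m$ with at least $m/2$ coordinates equal to $\pm1$, such that $\chi'-\chi$ satisfies all the constraints.*

Lovett and Meka obtain coordinates arbitrarily close to $\pm1$. The form above follows by compactness.

*Proof of Proposition 4.* **Step 1.** We claim that, for $m$ planar points and any budget $\mathsf B>0$, there are constraints of total cost at most $\mathsf B$ which imply
$$|w(S)|\le c\sqrt m\,\mathsf B^{-1/4}\tag{10}$$
for every index set $S$ cut out by a half-plane.

Let $\mathcal N_0=\{\emptyset\}$. For $k\ge1$, let $\mathcal N_k$ be a maximal family of such sets whose pairwise symmetric differences exceed $m2^{-k}$. We stop at the first $k$ with $2^k>m$, for which $\mathcal N_k$ contains all the sets. Lemma 1 gives $\#\mathcal N_k\le c_24^k$.

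By maximality, each $S\in\mathcal N_k$ has a parent $S'\in\mathcal N_{k-1}$ with $|1_S-1_{S'}|^2\le m2^{1-k}$. Put $u_k=c_24^k/\mathsf B$, and impose the constraints $(1_S-1_{S'},s_k)$, where
$$s_k=0\ \text{ if }u_k\le1/4,\qquad s_k^2=32\log(8u_k)\ \text{ otherwise}.$$
Their total cost is at most
$$\mathsf B\Big(\sum_{u_k\le1/4}u_k+\sum_{u_k>1/4}\frac1{64u_k}\Big)\le\mathsf B\Big(\frac13+\frac1{12}\Big).$$
Following the chain of parents and using $2^{-k/2}=(c_2/(\mathsf Bu_k))^{1/4}$, we obtain
$$|w(S)|\le\sum_ks_k\sqrt{m2^{1-k}}\le c\sqrt m\,\mathsf B^{-1/4}\sum_{u_k>1/4}u_k^{-1/4}\sqrt{\log(8u_k)}.$$
The last sum is bounded by an absolute constant, because $(u_k)$ is geometric with ratio 4. This proves (10).

**Step 2.** We extend (10) to wedges. Sort the points by their first coordinate. Every initial segment of this order is a disjoint union of dyadic blocks, with at most one block of each size $r\in\{1,2,4,\dots\}$, $r\le m$. There are at most $m/r$ dyadic blocks of size $r$.

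Apply Step 1 to each block of size $r$, with the budget $\frac14\mathsf B(r/m)^{3/2}$. The total cost is at most $\frac14\mathsf B\sum_r(r/m)^{1/2}\le\mathsf B$. A block of size $r$ contributes at most $c\sqrt m\,\mathsf B^{-1/4}(r/m)^{1/8}$ to the sum over a wedge. Summing over $r$ gives (10) for wedges.

**Step 3.** Start from $\chi=0\in[-1,1]^n$. Suppose that $m\ge1$ coordinates of $\chi$ differ from $\pm1$. Apply Step 2 to these indices in each of the $L$ configurations, with $\mathsf B=m/(16L)$.

Lemma 2 then moves at least half of these coordinates to $\pm1$. It changes every wedge sum by at most $c(Lm)^{1/4}$. We repeat until all coordinates are signs. After $k$ rounds $m\le n2^{-k}$, so the total change is at most $c(Ln)^{1/4}\sum_k2^{-k/4}$. ∎

*Proof of Corollary 1.* Let $r(t)=\psi(t)-\psi(t+1/2)$. This function equals $-1/2$ if $\{t\}<1/2$, and $1/2$ otherwise. Since $\psi(t)+\psi(t+1/2)=\psi(2t)$, we have
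$$\psi\big(t+\tfrac{1-\epsilon}4\big)=\tfrac12\psi(2t)+\tfrac\epsilon2\,r(t),\qquad\epsilon=\pm1.$$
Consider one iteration, which turns $\alpha$ into $\alpha'$. Taking $t=\beta j+\tau+\alpha_j/2$ gives
$$\sum_{j\in I}\psi(\beta j+\tau+\alpha_j')=\frac12\sum_{j\in I}\psi(2\beta j+2\tau+\alpha_j)+\frac12\sum_{j\in I}\epsilon_j\,r(\beta j+\tau+\alpha_j/2).\tag{11}$$

By periodicity we may assume that $\beta,\tau\in[0,1)$. Write $\beta=l/n+\beta'$ with $0\le l<n$ and $0\le\beta'<1/n$. The argument of $r$ in (11) is congruent modulo one to
$$t_j=\{lj/n+\alpha_j/2\}+\beta'j+\tau\in[0,3).$$

On $[0,3)$, the function $r$ is a linear combination of the six functions $1_{\{t<k/2\}}$, $1\le k\le6$, with coefficients in $[-1,1]$. Each condition $t_j<k/2$ says that $p_j^l$ lies in a given half-plane. The interval $I$ is the difference of two initial segments.

The last sum in (11) is thus a combination of at most twelve wedge sums with coefficients in $[-1,1]$. Each of them is bounded by $c_0\sqrt n$, so
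$$W(\alpha')\le\tfrac12W(\alpha)+6c_0\sqrt n.$$
Initially $W\le n/2$, and the result follows by iteration. ∎

### 6.3 Proofs of Section 5

*Proof of Theorem 1.* (i) Choose $\m_2$ as follows: its direction lies outside the closure of $\Omega$, and it is not parallel to a coordinate axis. Call this vector $\mu_2$. There is then a $\kappa$, depending only on $\Omega$, such that $\mathcal L(\mu,\kappa)$ contains $\mathcal P_q(\Omega)$ and all closed axis-parallel squares.

Use the slab design with $a=N^{2/5}$ and the offsets of Corollary 1. For $A\in\mathcal P_q(\Omega)$, the set $C_\varepsilon=A\cap[0,1-\varepsilon]^2$ belongs to $\mathcal L(\mu,\kappa)$ and has at most $q+4$ affine pieces. By (5),
$$|\Delta_N(X,C_\varepsilon)|\le\kappa N/a^2+c(q+4)\sqrt a\le c_\Omega\,q\,N^{1/5}.$$
As $\varepsilon\downarrow0$, the sets $C_\varepsilon$ increase to $A\cap U$, which therefore obeys the same bound. The same argument applies to $U$ itself, and (1) concludes.

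(ii) We use the standard halving argument. The indicator of a convex polygon with at most $q$ sides is a signed sum of at most $2q$ indicators of wedges, two for each non-vertical side.

Let $P\subset U$ have an even number $n$ of points, and apply Proposition 4 with $L=1$. Some wedge contains all of $P$, so at most $c_0n^{1/4}/2$ changes of sign make the two sign classes equal in size. Replacing $P$ by one class changes the proportion of points in any such polygon by at most $(2q+1)c_0n^{-3/4}$.

Start from $2^kN$ points that form a square grid, up to a vanishing proportion, and halve $k$ times. The initial error in the proportions tends to zero as $k\to\infty$, uniformly over convex sets. Hence
$$D(N,\mathcal P_q(\Omega))\le(2q+1)c_0N\sum_{i\ge1}(2^iN)^{-3/4}\le cqN^{1/4}.\qquad∎$$

The next lemma provides the pairs required in A2. After a translation, we may assume that $B_r\subset A$ for some $r>0$.

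**Lemma 3.** *The sets $v+sOA$, with $v$ in a bounded set, $s\in[0,1]$ and $O\in SO(d)$, satisfy A2. The members of the pairs are either empty or of the form $v_0+s'O_0A$ with $s'\le1+2\varepsilon/r$. If only $O=\mathrm{Id}$ is allowed, one may take $O_0=\mathrm{Id}$.*

*Proof.* A net of the parameters gives $(c/\varepsilon)^{q_1}$ sets $C_0=v_0+s_0O_0A$ such that every $C$ in the class is within Hausdorff distance $\varepsilon$ of one of them. Put
$$C^\pm=v_0+(s_0\pm2\varepsilon/r)O_0A,$$
with $C^-=\emptyset$ if the factor is negative. Then $\lambda(C^+\setminus C^-)\le c\varepsilon$, and $C+B_\varepsilon\subset C_0+B_{2\varepsilon}\subset C^+$.

Moreover $C^-+B_{2\varepsilon}\subset C_0\subset C+B_\varepsilon$. Comparing support functions gives $C^-+B_\varepsilon\subset C$. ∎

*Proof of Theorem 2.* We may assume that $N\ge3$. Only the copies of $A$ that meet $U$ matter, so $v$ ranges over a bounded set.

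Let $Q^+=[-\varepsilon,1+\varepsilon]^2$ and $Q^-=[2\varepsilon,1-2\varepsilon]^2$, the latter being empty if $\varepsilon>1/4$. With $C^\pm$ as in Lemma 3, the pairs $(C^-\cap Q^-,C^+\cap Q^+)$ and $(Q^-,Q^+)$ show that $\mathcal H(A)_U$ satisfies A2. Let $\mathcal K$ be the class of all the members of these pairs, for $\varepsilon\in(0,1]$.

(i) If $C_1\cap C_2$ is a convex body, then $S_{C_1\cap C_2}\le S_{C_1}+S_{C_2}$. Indeed, each regular boundary point of the intersection lies on $\partial C_1$ or $\partial C_2$, with the same normal.

Hence every member of $\mathcal K$ either has zero area or satisfies
$$S_C\le\nu:=(1+2/r)S_A+3S_{[0,1]^2}.$$
By Proposition 3(ii), A1 holds. Choose $\mu$ by Proposition 3(i), with $K=\sqrt{\log N}$. The result follows from (6) and (1).

(ii) Choose $\mu_2$ outside the closure of the tangent directions of $A$, and not parallel to a coordinate axis. Then $\mathcal K\subset\mathcal L(\mu,\kappa)$ for some $\kappa$, and all the members of $\mathcal K$ lie in $[-1,2]^2$.

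Use the slab design with independent offsets, uniform on $[0,1]$. The sum in (4) then has at most $6a$ independent centred terms, each bounded by one. Apply Hoeffding's inequality to the members $F$ of the pairs for $\varepsilon=1/N$, whose number is polynomial in $N$. We obtain offsets such that all these sets satisfy
$$|\Delta_N(X,F)|\le\kappa N/a^2+c\sqrt{a\log N}.$$
Every $C\in\mathcal H(A)_U$ lies between two of them whose areas differ by at most $c/N$. It therefore obeys the same bound, up to an additive constant. Take $a=(N^2/\log N)^{1/5}$ and apply (1). ∎

*Proof of Theorem 3.* By periodicity, we may restrict $v$ to $U$. Lemma 3 then gives A2, and the sets $C^+$ for $\varepsilon=h$ have diameter less than one when $N$ is large.

The curvature assumption implies $|\hat1_A(\xi)|\le c|\xi|^{-(d+1)/2}$ (Hlawka 1950). The Fourier transform of the indicator of $v+sOA$ obeys the same bound, multiplied by $s^{(d-1)/2}$. So A1 holds with a constant function $M$, and the sum in (9) gives $V_K(\mathrm{Id})\le cK^{(d-1)/2}$. Applying (6) to the periodic design proves the theorem when $N$ is a large $d$-th power.

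For general large $N$, write $N=\lfloor N^{1/d}\rfloor^d+N'$, where $N'\le N/2$. Taking unions of point families shows that $D^{\rm per}$ is subadditive in $N$. Repeating the decomposition on $N'$ bounds $D^{\rm per}(N,\mathcal S(A))$ by a constant plus a geometric series whose first term is $c(N\log N)^{1/2-1/(2d)}$. ∎

## References

Beck J (1987) Irregularities of distribution I. Acta Math 159:1–49

Beck J, Chen WWL (1987) Irregularities of Distribution. Cambridge University Press

Beretti T (2024) Fourier transform of planar convex bodies and discrepancy over intervals of rotations. Preprint

Bilyk D, Ma X, Pipher J, Spencer C (2011) Directional discrepancy in two dimensions. Bull Lond Math Soc 43:1151–1166

Bilyk D, Mastrianni M (2023) Lower bounds for the directional discrepancy with respect to an interval of rotations. J Fourier Anal Appl 29

Brandolini L, Colzani L, Iosevich A, Podkorytov A, Travaglini G (2001) Geometry of the Gauss map and lattice points in convex domains. Mathematika 48:107–117

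Brandolini L, Travaglini G (2022) Irregularities of distribution and geometry of planar convex sets. Adv Math 396:108162

Chen WWL, Travaglini G (2009) Deterministic and probabilistic discrepancies. Ark Mat 47:273–293

Étoré P, Fort G, Jourdain B, Moulines E (2011) On adaptive stratification. Ann Oper Res 189:127–154; arXiv:0809.1135

Hardy GH (1916) On Dirichlet's divisor problem. Proc London Math Soc (2) 15:1–25

Haussler D (1995) Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik–Chervonenkis dimension. J Combin Theory Ser A 69:217–232

Hlawka E (1950) Über Integrale auf konvexen Körpern I. Monatsh Math 54:1–36

Lovett S, Meka R (2015) Constructive discrepancy minimization by walking on the edges. SIAM J Comput 44:1573–1582

Matoušek J (1995) Tight upper bounds for the discrepancy of half-spaces. Discrete Comput Geom 13:593–601

Matoušek J (1999) Geometric Discrepancy: An Illustrated Guide. Springer

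Montgomery HL (1994) Ten Lectures on the Interface Between Analytic Number Theory and Harmonic Analysis. American Mathematical Society

Spencer J (1985) Six standard deviations suffice. Trans Amer Math Soc 289:679–706
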